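\documentclass[11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Validity of the nonlinear Schr\"odinger approximation over exponentially long times for envelope solitons of the water wave problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
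\maketitle

\begin{abstract}
The nonlinear Schr\"odinger (NLS) equation predicts that the surface of sufficiently deep water carries envelope solitons, that is, wave packets which travel without spreading. The classical justification theorems confirm this for packets of amplitude $\eps$ on times of order $\eps^{-2}$. We prove that the NLS soliton approximates a finite energy solution of the full two-dimensional gravity water wave problem up to times $e^{c/\eps}$, with the usual error $\cO(\eps^{3/2})$ in Sobolev norms. The result holds in finite depth for every wave number for which the NLS equation is focusing. It needs no assumption on resonances or on the stability of the packet.
\end{abstract}

\section{Introduction}

The best known prediction of the NLS equation is the envelope soliton. On the natural time scale of the NLS approximation, however, even a linear wave packet spreads only by a bounded factor. To decide whether water waves really possess long-lived envelope solitons, one has to go far beyond this scale.

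We consider the irrotational flow of an ideal fluid in $-1<y<\eta(x,t)$, $x\in\R$, with gravity and depth scaled to one. Let $v$ be the $x$-derivative of the trace of the velocity potential on the surface. The equations of Zakharov and Craig--Sulem \cite{Z68,CS93} for $u=(\eta,v)$ are
\begin{equation}\label{WW}
\partial_t\eta+\partial_xq=0,\qquad
\partial_tv+\partial_x\Big(\eta+\frac{v^2}{2}-\frac{(v\,\partial_x\eta-\partial_xq)^2}{2(1+(\partial_x\eta)^2)}\Big)=0 .
\end{equation}
Here $q=K(\eta)v$ is the surface value of the stream function $\Psi$, which solves
\begin{equation}\label{stream}
\Delta\Psi=0,\qquad \Psi|_{y=-1}=0,\qquad (\partial_y\Psi-\partial_x\eta\,\partial_x\Psi)|_{y=\eta}=v .
\end{equation}
The operator $K_0=K(0)$ has the symbol $\tanh(k)/k$. We put $J=K_0^{1/2}$, so that the dispersion relation is $\omega(k)=kJ(k)$.

Fix $k_0>0$ and let $\omega_0=\omega(k_0)$, $c=\omega'(k_0)$ and $b=-\omega''(k_0)/2>0$. The ansatz $u=\eps\psi_{NLS}+\cO(\eps^2)$, with
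\begin{equation}\label{ansatz}
\eps\psi_{NLS}(x,t)=\eps\Big(A\big(\eps(x-ct),\eps^2t\big)e^{i(k_0x-\omega_0t)}+c.c.\Big)\begin{pmatrix}1\\ k_0/\omega_0\end{pmatrix},
\end{equation}
leads to the NLS equation
\begin{equation}\label{NLS}
i\partial_TA=b\,\partial_X^2A+\nu|A|^2A .
\end{equation}
The coefficient is classical, see \cite{HO72} and \cite[Chapter 16]{W74}. With $\tau=\tanh k_0$,
\begin{equation}\label{nu}
\nu=\frac{2k_0^3}{\omega_0}\left[\frac{9\tau^4-10\tau^2+9}{8\tau^3}-\frac1{k_0}\Big(1+\frac{(2c-\omega_0/(2k_0))^2}{1-c^2}\Big)\right].
\end{equation}
It is positive above the Benjamin--Feir threshold $k_0\approx1.363$. In that case \eqref{NLS} has the soliton
\begin{equation}\label{soliton}
A(X,T)=A_0(X)e^{-iT},\qquad A_0(X)=\sqrt{2/\nu}\;\mathrm{sech}\big(X/\sqrt b\big).
\end{equation}
Our result is the following.

\begin{theorem}\label{main}
Let $k_0>0$ be such that $\nu>0$, let $s\ge 3$ be an integer, and let $\psi_{NLS}$ be given by \eqref{ansatz} and \eqref{soliton}. There exist $\eps_0,c_*,C>0$ such that for all $\eps\in(0,\eps_0)$ and
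\[
L=e^{c_*/\eps}
\]
the water wave problem \eqref{WW} has a solution $u\in C([-L,L],H^s(\R,\R^2))$ with
\[
\sup_{|t|\le L}\|(u-\eps\psi_{NLS})(\cdot,t)\|_{H^s}\le C\eps^{3/2},\qquad
\sup_{|t|\le L}\|(u-\eps\psi_{NLS})(\cdot,t)\|_{L^\infty}\le C\eps^{2}.
\]
Moreover, there is a function $u_p(\xi,t)$ of period $2\pi/(\omega_0-ck_0+\eps^2)$ in $t$ such that
\[
|u(x,t)-u_p(x-ct,t)|\le e^{-L}\qquad\text{for } |x-ct|\le L,\ |t|\le L .
\]
\end{theorem}

The position and the phase of the soliton are exactly those given by \eqref{NLS}; they are not readjusted in time. Three features of the problem stand in the way of such a statement:
\begin{itemize}
\item The packet is in resonance with infinitely many free waves, so an exactly periodic localized pulse is not expected to exist.
\item The equations are quasilinear and nonlocal.
\item After a normal form transformation, Gronwall's inequality still allows the error to grow like $e^{C\eps^2t}$. In this way even an exponentially small residual would only lead to times of order $\eps^{-3}$.
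\end{itemize}

The NLS equation was derived for water waves in \cite{Z68,HO72}. Envelope solitons were observed in wave tanks \cite{YL75} and are very long-lived in simulations \cite{DZ08}. For general envelopes and times $\cO(\eps^{-2})$, the approximation was justified in \cite{TW12,IT19} for infinite depth, in \cite{DSW16} for finite depth, in \cite{D21} with surface tension, and in \cite{WY26} for deep hydroelastic waves. He\ss{} \cite{H20} reached the same time scale for a class of quasilinear water wave models with an arbitrary loss of derivatives. Logarithmically longer times occur in the study of Stokes waves in \cite{CS23}, and a gain of a small power was obtained for a Klein--Gordon equation in \cite{FG22}. We know of no earlier result which follows an envelope soliton of \eqref{WW} beyond a fixed power of $1/\eps$. With surface tension there are steady envelope solitary waves \cite{IK90}, but only at a wave number where phase and group velocity coincide. No such $k_0$ exists for \eqref{WW}.

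The closest work is that of Groves and Schneider \cite{GS01,GS05,GS08} on semilinear and quasilinear Klein--Gordon equations; see also \cite{DPS24}. They construct time-periodic pulses with small tails, in \cite{GS08} on exponentially long intervals, by writing the equation as an evolution in the space variable. From these papers we take the idea of using reversibility to find a periodic pulse with tails, and of combining it with a finite speed of propagation. For \eqref{WW} the spatial evolution is ill-posed and there is no exact domain of dependence, so both steps need a different proof.

We proceed as follows. Section \ref{sec2} collects the structure of \eqref{WW} in the frame moving with the packet. In Section \ref{sec3} we construct a localized time-periodic approximation with residual $e^{-c_0/\eps}$. Section \ref{sec4} corrects it twice. The first correction is time-periodic. It moves the residual to a distance of order $L/\eps$ from the packet, leaving only $\cO(e^{-3L})$ near the packet. This is possible because all short waves move backwards relative to the packet and cross it only once. The second correction removes the residual for $|t|\le L$. It is estimated with a weight that decreases in time faster than any instability of the packet could grow.

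Several of the tools are classical. Frequency truncation in analytic norms is used for exponential averaging in \cite{MS03}, monotone weights go back to \cite{K83} and \cite{A01}, and the Newton scheme is that of \cite{M61}.

\medskip
\noindent{\bf Notation.} We write $\la x\ra=(1+|x|^2)^{1/2}$ and
\[
\xi=x-ct,\quad X=\eps\xi,\quad \Omega_0=\omega_0-ck_0,\quad \Omega=\Omega_0+\eps^2,\quad \theta=k_0\xi-\Omega t,\quad \T=\R/(2\pi/\Omega)\mathbb Z .
\]
Further $D=-i\partial_\xi$ and $\partial=(\partial_\xi,\partial_t)$. The $n$-th harmonic of a function on $\R\times\T$ is its part proportional to $e^{-in\Omega t}$, and $k$ is the frequency dual to $\xi$. \emph{Even} and \emph{odd} refer to $(\xi,t)\mapsto(-\xi,-t)$. By $\|\cdot\|$ and $(\cdot,\cdot)$ we denote the norm and scalar product of $L^2$ in $(\xi,t)$. We fix an even $\chi\in C_c^\infty((-1,1))$ with $\chi=1$ on $[-\frac12,\frac12]$. Constants in $\lesssim$ and $\cO$ are independent of $\eps$ and of the parameters $L$ and $\Lambda$, and $\eps$ is always small. A \emph{weight} is a positive function with $\varrho(z)\le C\varrho(z')\la z-z'\ra^C$ for all points $z,z'$, with such a constant $C$.

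\section{The water wave problem in the moving frame}\label{sec2}

In the variables $(\xi,t)$ we write \eqref{WW} as $\Res(u)=0$, where
\[
\Res(u)=\partial_tu+\partial_\xi F(u),\qquad F(u)=(\sA(D)-c)u+N(u),\qquad \sA=\begin{pmatrix}0&K_0\\1&0\end{pmatrix},
\]
and $N$ vanishes to second order. The map $F$ preserves evenness, so $\Res$ sends even functions to odd ones. The matrix $\sA(k)$ has the eigenvalues $\pm J(k)$. For $+J(k)$ we use the right and left eigenvectors $e(k)=(1,1/J(k))^T$ and $e^*(k)=\frac12(1,J(k))$.

On $\R\times\T$, the operator $(\partial_t+\partial_\xi F'(0))^{-1}\partial_\xi$ has the symbol
\begin{equation}\label{G}
\cG(n,k)=k\big(k\sA(k)-ck-n\Omega\big)^{-1}
=\frac{-k}{(ck+n\Omega)^2-\omega(k)^2}\begin{pmatrix}ck+n\Omega&\tanh k\\ k&ck+n\Omega\end{pmatrix}.
\end{equation}
Since $0<c<1$, the function $\cG(0,k)=(\sA(k)-c)^{-1}$ is regular at $k=0$. For $\eps=0$ the singular set of $\cG$ is therefore
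\[
\mathcal C=\{(n,k):\ k\ne0,\ \pm\omega(k)-ck=n\Omega_0\}.
\]
We call $\pm(1,k_0)$ the \emph{carrier points} and the other elements of $\mathcal C$ the \emph{radiation points}. Only finitely many of them have $k$ in a given bounded set.

\begin{lemma}\label{resonances}
Each radiation point satisfies either $nk<0$, or $n=0$ and $|k|>k_0$. It corresponds to a simple real pole of $\cG(n,\cdot)$, at distance $\cO(\eps^2)$ from $k$. No two points of $\mathcal C$ differ by $(1,k_0)$.
\end{lemma}

\noindent\textbf{Proof.} By symmetry let $k>0$. There $\omega$ is increasing and $\omega''<0$. The function $-\omega(k)-ck$ is negative and has a negative derivative. The function $\omega(k)-ck$ is positive on $(0,k_0]$, has its maximum $\Omega_0$ at $k_0$, and has a negative derivative for $k>k_0$. This gives the first two claims.

If two points of $\mathcal C$ differed by $(1,k_0)$, then $\pm\omega(k+k_0)\pm\omega(k)=\omega(k_0)$ for some $k\ne0,-k_0$. By monotonicity this means $\omega(k_1+k_2)=\omega(k_1)+\omega(k_2)$ for some $k_1,k_2>0$, which contradicts strict concavity. \qed
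\medskip

Next we linearize. For any $u$, not necessarily a solution, put
\[
B=\frac{v\,\partial_\xi\eta-\partial_\xi q}{1+(\partial_\xi\eta)^2},\qquad V=v-B\,\partial_\xi\eta,\qquad a=1+\partial_tB+(V-c)\partial_\xi B .
\]
For a variation $U=(\zeta,\dot v)$ let $w=\dot v-\partial_\xi(B\zeta)$ be the good unknown. The shape derivative formula \cite{L05} says that the variation of $q$ is $\dot q=K(\eta)w+V\zeta$. Hence
\begin{equation}\label{Fprime}
F'(u)U=-cU+\big(\dot q,\ (1+V\partial_\xi B)\zeta+Vw+B\,\partial_\xi\dot q\big).
\end{equation}
Let $\Sigma$ be the matrix that exchanges the two components. Since $K(\eta)$ is symmetric, \eqref{Fprime} shows that $\Sigma F'(u)$ is symmetric. It also shows that $\Res'(u)U=(f_1,f_2)$ is equivalent to
\begin{equation}\label{good}
\begin{aligned}
\partial_t\zeta+\partial_\xi\big((V-c)\zeta+K(\eta)w\big)&=f_1,\\
\partial_tw+\partial_\xi\big((V-c)w+a\zeta\big)&=f_2-\partial_\xi(Bf_1).
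\end{aligned}
\end{equation}

The states at which we linearize will satisfy, for a weight $\varrho$ and some $\Lambda\ge1$,
\begin{equation}\label{H}
|\partial^\alpha(\partial/\Lambda)^\beta u|\le C\varrho\qquad\text{for }|\alpha|\le d_0,\ |\beta|\le m .
\end{equation}
Here $d_0$ is a sufficiently large absolute constant and $m$ is a fixed integer. It is important that $d_0$ does not depend on $m$.

\begin{lemma}\label{kernel}
Assume \eqref{H} with $\sup C\varrho$ small. Then $K(\eta)=K_0+K^\flat$, where $K^\flat$ has an integral kernel with
\[
|\partial^\alpha(\partial/\Lambda)^\beta K^\flat(t;\xi,\xi')|\lesssim\varrho(\xi,t)\,e^{-|\xi-\xi'|}\qquad\text{for }|\alpha|\le d_0-2,\ |\beta|\le m .
\]
Here the derivatives act on all three variables. The functions $B$, $V$ and $a-1$ satisfy \eqref{H} for $|\alpha|\le d_0-4$. All these quantities extend holomorphically, with the same bounds, to complex $u$ satisfying \eqref{H}.
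\end{lemma}

\noindent\textbf{Proof.} With $\sigma=\xi-\xi'$, the Dirichlet Green function of the strip $|y|<1$ is
\[
G=\frac1{4\pi}\log\frac{\sinh^2(\pi\sigma/4)+\cos^2(\pi(y+y')/4)}{\sinh^2(\pi\sigma/4)+\sin^2(\pi(y-y')/4)} .
\]
Green's formula for \eqref{stream} on the surface reads $(1+I_1)q=(K_0+I_2)v$. The kernel of $K_0+I_2$ is $2G$ and that of $I_1$ is $2(\partial_{y'}-\partial_\xi\eta(\xi')\partial_{\xi'})G$, both taken at $y=\eta(\xi)$, $y'=\eta(\xi')$. Since $K_0$ has the kernel $\frac1\pi\log|\coth(\pi\sigma/4)|$, we have $I_1=I_2=0$ for $\eta=0$.

For $|\sigma|\ge1$ the kernels of $I_1$ and $I_2$ are analytic functions of $\sigma$, $\eta(\xi)$, $\eta(\xi')$ and $\partial_\xi\eta(\xi')$, of size $\cO(e^{-\pi|\sigma|/2})$. For $|\sigma|\le2$ the function $G+\frac1{4\pi}\log(\sigma^2+(y-y')^2)$ is analytic. The logarithm contributes $p_2/(\pi(1+p_1^2))$ to $I_1$ and $-\frac1{2\pi}\log(1+p_1^2)$ to $I_2$, where
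\[
p_1=\frac{\eta(\xi)-\eta(\xi')}{\sigma},\qquad p_2=\frac{\eta(\xi)-\eta(\xi')-\sigma\partial_\xi\eta(\xi')}{\sigma^2}
\]
are averages of $\partial_\xi\eta$ and $\frac12\partial_\xi^2\eta$. Thus $I_1$, $I_2$ and $I_3=I_2-I_1K_0$ satisfy the asserted kernel bounds, even with $e^{-5|\sigma|/4}$. Now
\[
K^\flat=I_3-I_1(1+I_1)^{-1}I_3 .
\]
By a Neumann series, $(1+I_1)^{-1}$ is bounded on the functions that are $\cO(e^{-|\xi-\xi'|})$, uniformly in $\xi'$. Its time derivatives are given by the resolvent identity, and derivatives in $\xi,\xi'$ fall on the outer factors. This proves the bound for $K^\flat$. The other claims follow from the formulas. \qed

\section{Residual estimates}\label{sec3}

Let $\delta=k_0/4$ and let $\Pi$ be the multiplier with symbol $\chi((k-nk_0)/\delta)$. By Lemma \ref{resonances} its support contains no radiation point. We will solve the truncated equation
\begin{equation}\label{trunc}
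u+\Pi\cG N(u)=0
\end{equation}
exactly. Its solutions satisfy $\Res(u)=(1-\Pi)\partial_\xi N(u)$.

Write functions on $\R\times\T$ as $f=\sum_nf_n(X)e^{in\theta}$. Let $\lambda$ be dual to $X$, so that $k=nk_0+\eps\lambda$, and put
\[
\|f\|_{\cA^r}^2=\sum_{j\le2}\sum_n\int e^{2\sqrt b|\lambda|}\la\lambda\ra^2\la n\ra^2\la k\ra^{2r}\,|\partial_\lambda^j\widehat f_n(\lambda)|^2\,d\lambda .
\]
For envelopes $A(X)$ we use the space $\cA$, defined in the same way without $n$ and $k$. It does not depend on $\eps$ and contains $A_0$. These spaces are algebras for $r\ge 0$, uniformly in $\eps$. Indeed, $\la\lambda\ra\la n\ra$ is the weight of $H^1\otimes H^1$ and the other factors are submultiplicative up to a constant. Moreover $|\partial_\xi^jf|\lesssim\la X\ra^{-2}\|f\|_{\cA^r}$ for $j\le r$. We take $r+\frac12$ to be a large integer and set $\mathcal X=\cA^{r+1}\times\cA^r$.

\begin{lemma}\label{analytic}
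$N$ is a bounded analytic map from a ball of $\mathcal X$ to $\mathcal X$, uniformly in $\eps$.
\end{lemma}

\noindent\textbf{Proof.} By the algebra property it suffices to treat $(\eta,v)\mapsto q\in\cA^{r+1}$. On $-1<z<0$ use the norms $\|f\|_{(j)}=\sum_{i\le j}\|\partial_z^if\|_{L^2_z\cA^{j-i}}$, which are algebra norms for integers $j\ge1$. Flatten the fluid domain by $y=z+(1+z)\tilde\eta$, where $\tilde\eta=e^{z\la D\ra}\eta$ satisfies $\|\tilde\eta\|_{(r+3/2)}\lesssim\|\eta\|_{\cA^{r+1}}$. Then \eqref{stream} becomes
\[
\Delta\Psi=\nabla\cdot f,\qquad \Psi|_{z=-1}=0,\qquad(\partial_z\Psi-f_2)|_{z=0}=v,\qquad f=Q(z,\tilde\eta,\nabla\tilde\eta)\nabla\Psi ,
\]
with an analytic matrix $Q$ that vanishes for $\eta=0$. For given $f$ this is a coercive boundary value problem in $z$ which depends smoothly on $k$. Its solution satisfies $\|\Psi\|_{(r+3/2)}\lesssim\|f\|_{(r+1/2)}+\|v\|_{\cA^r}$. A Neumann series and the trace estimate complete the proof. \qed
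\medskip

We write $N(u)=N_2(u,u)+N_3(u,u,u)+\dots$ with symmetric forms. By \eqref{Fprime}, $N_2$ and $N_3$ are built from $K_0$, $\partial_\xi$ and products, so they have smooth symbols.

To separate the carrier, let $f^{(1)}$ be the first harmonic of $f$ and define
\[
\sE A=\chi\Big(\frac{D-k_0}{2\delta}\Big)e(D)\big(Ae^{i\theta}\big)+c.c.,\qquad
(\sP f)(X)\,e^{i\theta}=\chi\Big(\frac{D-k_0}{\delta}\Big)D\,e^*(D)f^{(1)} .
\]
The maps $\sE:\cA\to\mathcal X$ and $\sP:\mathcal X\to\cA$ are uniformly bounded. For $|k-k_0|\le\delta$ we have $\omega(k)-ck-\Omega=-\eps^2-(k-k_0)^2\,\tilde b(k)$ with $\tilde b>0$ and $\tilde b(k_0)=b$. Extend $\tilde b$ to a smooth positive function that is constant for large $|k|$. On real functions,
\[
\Pi\cG=\eps^{-2}\,\sE\gamma_\eps\sP+\Gamma,\qquad \gamma_\eps(\lambda)=\frac{-1}{1+\lambda^2\,\tilde b(k_0+\eps\lambda)} ,
\]
where $\Gamma$ has a regular symbol. On the support of $\Pi$ we have $ck+n\Omega\sim n\omega_0$ for large $|n|$. So by \eqref{G} the entries of $\Gamma$ are bounded, and the upper right entry is $\cO(\la k\ra^{-1})$, together with their $k$-derivatives. Hence $\Gamma$ is uniformly bounded on $\mathcal X$. Note also that $\gamma_\eps-\gamma_0$ and its derivatives are $\cO(\eps)$.

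\begin{lemma}\label{approx}
For every $m_0$ there is a real even function
\[
u_a=\eps\,\sE A+\eps^2W_2+\eps^3W_3,\qquad W_2=-\Gamma N_2(\sE A,\sE A),
\]
on $\R\times\T$, with $\|A-A_0\|_{\cA}\lesssim\eps$ and $\widehat A$ supported in $|\eps\lambda|\le\delta$, such that for $|\alpha|\le m_0$
\begin{gather}
|\partial^\alpha\sE A|+|\partial^\alpha W_2|+|\partial^\alpha W_3|\lesssim\la X\ra^{-2},\qquad |\partial^\alpha(u_a-\eps\psi_{NLS})|\lesssim\eps^2\la X\ra^{-2},\label{ua}\\
\|\Res(u_a)\|\le e^{-c_0/\eps},\qquad c_0=\sqrt b\,\delta/2 .\label{res}
\end{gather}
\end{lemma}

\noindent\textbf{Proof.} We work with real even functions, which for envelopes means $A(-X)=\overline{A(X)}$. The function $u=\eps\sE A+\eps^2W$ solves \eqref{trunc} if
\[
W+\eps^{-2}\Gamma N(u)=0,\qquad A+\eps^{-3}\gamma_\eps\sP N(u)=0 .
\]
In this proof, $\cO(\eps)$ is meant in $C^1$ on bounded sets. By Lemma \ref{analytic} and the contraction principle, the first equation gives $W=W_2(A)+\cO(\eps)$ in $\mathcal X$. The term $N_2(\sE A,\sE A)$ has only the harmonics $0,\pm2$ and is annihilated by $\sP$. So the second equation becomes
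\[
A+\gamma_\eps T_\eps(A)=\cO(\eps),\qquad T_\eps(A)=\sP\big(2N_2(\sE A,W_2)+N_3(\sE A,\sE A,\sE A)\big).
\]
The map $T_\eps$ is a trilinear multiplier in $(A,A,\bar A)$. Its symbol is a smooth function of $(\eps\lambda_1,\eps\lambda_2,\eps\lambda_3,\eps^2)$, compactly supported in the first three arguments. Its value at the origin is the cubic coefficient obtained by eliminating the second harmonic with $\cG(2,2k_0)$ and the mean flow with $\cG(0,0)$. This is how the coefficient $\nu$ in \eqref{NLS} is defined.

The symbol differs from $\nu$ by $\cO(\eps(1+\sum|\lambda_i|))$, and its $\lambda$-derivatives are $\cO(\eps)$. By Young's inequality, $T_\eps(A)-\nu|A|^2A$ is $\cO(\eps)$ in the norm of $\cA$ without the factor $\la\lambda\ra$. The multiplier $\gamma_\eps$ restores this factor. We arrive at
\[
A+\nu\gamma_0(|A|^2A)=\cO(\eps)\quad\text{in }\cA,\qquad \gamma_0=-(1-b\,\partial_X^2)^{-1}.
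\]
The left-hand side vanishes at $A_0$, where its derivative is
\begin{equation}\label{linNLS}
\mathcal J\tilde A=\tilde A+\nu\gamma_0\big(2A_0^2\tilde A+A_0^2\overline{\tilde A}\big).
\end{equation}
This is a compact perturbation of the identity on $\la X\ra L^2$. The same is true on $\cA$, whose norm is equivalent to that of $\la X\ra^{-2}H^1$ on the lines $\mathrm{Im}\,X=\pm\sqrt b$. The real and imaginary parts of an element of the kernel are decaying solutions of scalar second order equations, hence multiples of $A_0'$ and $A_0$. The symmetry requires an even real part and an odd imaginary part, so both vanish. Thus $\mathcal J$ is invertible on the symmetric subspace of either space.

The contraction principle now gives $A=A_0+\cO(\eps)$. The support of $\widehat A$ is determined by $\sP$. The bounds \eqref{ua} follow for $r\ge m_0$, since $|n|\lesssim\la k\ra$ on the support of $\Pi$. Finally $\|N(u_a)\|_{\mathcal X}\lesssim\eps^2$, and $1-\Pi$ is supported in $|\lambda|\ge\delta/(2\eps)$. This gives \eqref{res}. \qed

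\section{The error estimates}\label{sec4}

\subsection{A weighted energy inequality}

In this subsection the domain is $\R^2$ or $\R\times\T$. For an even integer $m$ put
\[
M=\big(1-\Lambda^{-2}(\partial_\xi^2+\partial_t^2)\big)^{m/2}.
\]
For an operator $T$, let $T_\beta$ be its $\beta$-fold commutator with $\partial/\Lambda$. We write $T\in\cB^0(\varrho)$ if
\[
\|\varrho_1T_\beta Y\|\lesssim\|\varrho_1\varrho\,Y\|\qquad\text{for all }|\beta|\le m\text{ and all weights }\varrho_1 .
\]
We write $T\in\cB^r(\varrho)$ if $\la D\ra^{-r}T$ and $T\la D\ra^{-r}$ belong to $\cB^0(\varrho)$.

Multipliers whose symbols are bounded with all derivatives lie in $\cB^0(1)$. By Leibniz's rule, $MTM^{-1}$ is a linear combination of operators $T_\beta(\partial/\Lambda)^{\beta'}M^{-1}$ with $|\beta|+|\beta'|\le m$. For $M^{-1}TM$ the factors appear in reverse order. Therefore
\begin{equation}\label{conj}
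\|\varrho_1M^{\pm1}TM^{\mp1}Y\|\lesssim\|\varrho_1\varrho\,Y\|\qquad\text{for }T\in\cB^0(\varrho).
\end{equation}

The operators below are finite sums of products of three kinds of factors: multipliers in $D$, possibly conjugated by an exponential; functions as in \eqref{H}; and kernels as in Lemma \ref{kernel}. For fixed $t$ they are pseudo-differential operators in $\xi$. Their order and their weight are given by the usual calculus for symbols bounded by $\varrho\la k\ra^r$, see \cite[Sections 18.5--18.6]{H85}. Each such estimate involves a fixed number of derivatives of the coefficients, and this determines $d_0$. A commutator with $\partial/\Lambda$ only applies $\partial/\Lambda$ to the coefficients, which preserves their bounds. This is why $d_0$ does not depend on $m$.

We symmetrize \eqref{good} by
\[
\cS U=\big(\sqrt a\,\zeta,\ Jw\big).
\]
Then $\cS^{\pm1}\in\cB^1(1)$ and $\cS-\mathrm{diag}(1,J)\in\cB^1(\varrho)$.

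\begin{lemma}\label{energy}
Let $u$ be real and satisfy \eqref{H} with $\varrho\lesssim\eps$. Let $\mu\le1$ be a weight, and let $\varphi$ be a smooth real function with bounded gradient such that
\[
|\partial_\xi\varphi|\le\tfrac12,\qquad|\partial^\alpha\partial_\xi\varphi|\lesssim\mu\ \text{ for all }\alpha,\qquad|\partial^\alpha\varphi|\lesssim\Lambda\varrho\ \text{ for }|\alpha|\ge2 .
\]
Then $e^\varphi\cS^{\pm1}e^{-\varphi}\in\cB^1(1)$. For $\cL=e^\varphi\,\cS\,\Res'(u)\,\cS^{-1}e^{-\varphi}$ and all real $Y\in H^1$,
\[
(M^{\pm1}\cL M^{\mp1}Y,Y)\ge\iint(c\,\partial_\xi\varphi-\partial_t\varphi-C\varrho)|Y|^2-C\|\mu^{1/2}Y\|\,\|\mu^{1/2}\la D\ra^{-1/2}Y\| .
\]
The constant depends only on $m$ and on the constants in the hypotheses.
\end{lemma}

\noindent\textbf{Proof.} By \eqref{good}, $\cS\,\Res'(u)\,\cS^{-1}=\partial_t+T+T'$ with
\[
T=(V-c)\partial_\xi+\begin{pmatrix}0&\sqrt a\,\partial_\xi J\\ J\partial_\xi\sqrt a&0\end{pmatrix}.
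\]
The nonzero entries of $T'$ are
\[
\partial_\xi V-\tfrac12(\partial_t+(V-c)\partial_\xi)\log a,\qquad\sqrt a\,\partial_\xi K^\flat J^{-1},\qquad J\circ\partial_\xi\circ V\circ J^{-1}-V\partial_\xi .
\]
They belong to $\cB^0(\varrho)$. The matrix in $T$ is skew-symmetric, so $|((\partial_t+T)Y,Y)|\lesssim\|\varrho^{1/2}Y\|^2$.

The functions $J^{\pm1}$ are holomorphic symbols in $|\mathrm{Im}\,k|\le1$. A shift of the contour shows that $e^\varphi J^{\pm1}e^{-\varphi}$ has the amplitude
\[
J^{\pm1}\Big(k+i\,\frac{\varphi(\xi,t)-\varphi(\xi',t)}{\xi-\xi'}\Big).
\]
So it differs from $J^{\pm1}$ by an operator of one order less with weight $\mu$. The same holds for $\partial_\xi$. The kernel of $e^\varphi K^\flat e^{-\varphi}$ obeys the bounds of Lemma \ref{kernel} with $e^{-|\xi-\xi'|/2}$. This gives the claim on $\cS$, and
\[
\cL=\partial_t+T+(c\,\partial_\xi\varphi-\partial_t\varphi)+T''+T''',\qquad T''\in\cB^0(\varrho),\quad T'''\in\cB^{-1/2}(\mu).
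\]

It remains to conjugate by $M$. The last two terms are covered by \eqref{conj}. For $\beta\ne0$ the operator $T_\beta$ has order one and weight $\Lambda^{-1}\varrho$, because a derivative falls on $V$ or $\sqrt a$. It is accompanied by $(\partial/\Lambda)^{\beta'}M^{-1}$ with $|\beta'|<m$, and the symbol of $\Lambda^{-1}\la D\ra(\partial/\Lambda)^{\beta'}M^{-1}$ is bounded with all derivatives. Hence $M^{\pm1}TM^{\mp1}-T$ contributes $\cO(\|\varrho^{1/2}Y\|^2)$. So does the commutator of $M$ with $c\,\partial_\xi\varphi-\partial_t\varphi$, by the last hypothesis on $\varphi$. \qed

\subsection{The Newton scheme}

Both corrections are obtained from the following version of the iteration in \cite{M61}. Let $\mathcal Y_j$ and $\mathcal Z_j$ be Sobolev scales on $\R\times\T$ or on $\R\times(-L,L)$, possibly with a parity condition. Their norms are $\|h\|_j=\|Wh\|_{H^j}$, with a positive function $W$ for each component. We put
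\[
|h|_{j,\Lambda}=\|h\|_0+\Lambda^{-j}\|h\|_j .
\]
Conjugating the standard smoothing operators by $W$ gives operators $S_\Lambda$ with
\[
\|S_\Lambda h\|_{i+j}\lesssim\Lambda^j\|h\|_i,\qquad\|(1-S_\Lambda)h\|_i\lesssim\Lambda^{-j}\|h\|_{i+j}.
\]
Fix an integer $d\ge1$. For $\Lambda\ge L$ we call $R$ \emph{$\Lambda$-admissible} if $\|R\|_{d+j}\le L^{-2}\Lambda^j$ for $0\le j\le70d$. This property persists when $\Lambda$ is increased.

\begin{lemma}\label{newton}
Let $L$ be large, and let $\Phi$ map the ball $\|R\|_d\le L^{-2}$ of $\mathcal Y_d$ to $\mathcal Z_0$. Assume:
\begin{itemize}
\item[(i)] $\Phi$ is $C^2$ with derivatives bounded independently of $L$, and $\|\Phi(0)\|_0\le L^{-12d}$.
\item[(ii)] If $R$ is $\Lambda$-admissible, then $\|\Phi(R)\|_{61d}\le\Lambda^{62d}$.
\item[(iii)] If $R$ is $\Lambda$-admissible and $f\in\mathcal Z_{61d}$, then $\Phi'(R)h=f$ has a solution with $|h|_{60d,\Lambda}\le\Lambda^d|f|_{61d,\Lambda}$.
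\end{itemize}
Then $\Phi(R)=0$ for some $R$ with $\|R\|_d\le L^{-9d}$.
\end{lemma}

\noindent\textbf{Proof.} Let $\Lambda_0=L$, $\Lambda_{n+1}=\Lambda_n^{3/2}$ and $R_0=0$. Suppose that $R_n$ is $\Lambda_n$-admissible and $\|\Phi(R_n)\|_0\le\Lambda_n^{-12d}$. For $\Lambda=\Lambda_n^{5/4}$, (ii) gives $|\Phi(R_n)|_{61d,\Lambda}\le2\Lambda_n^{-12d}$. Solve $\Phi'(R_n)h_n=-\Phi(R_n)$ by (iii) with this $\Lambda$, and set $R_{n+1}=R_n+S_{\Lambda_{n+1}}h_n$. Then
\[
\|h_n\|_d\lesssim\Lambda^{2d}\Lambda_n^{-12d}=\Lambda_n^{-19d/2},\qquad
\|(1-S_{\Lambda_{n+1}})h_n\|_d\lesssim\Lambda_{n+1}^{-59d}\Lambda^{61d}\Lambda_n^{-12d}\le\Lambda_n^{-24d}.
\]
Summing the first bound gives $\|R_{n+1}\|_{d+j}\le L^{-9d}\Lambda_{n+1}^j$ for $j\le 70d$. By Taylor's formula, $\|\Phi(R_{n+1})\|_0\le C\Lambda_n^{-19d}\le\Lambda_{n+1}^{-12d}$. So the induction continues, and $R_n$ converges in $\mathcal Y_d$ to a zero of $\Phi$. \qed
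\medskip

In our two applications $\Phi$ is built from $\Res(u_0+R)$ with a fixed $u_0$. The functions $W$ are bounded below, $\log W$ has bounded derivatives, and on the target space $|\partial_\xi\log W|\le\frac12$. We always take $d\ge d_0+20$, so that admissibility implies \eqref{H} for $u=u_0+R$ by Sobolev's embedding.

By Lemma \ref{kernel}, $K(\eta)$ is then bounded in these spaces. By \eqref{Fprime}, $\Res'(u)$ and $\Res''(u)$ are built from $K(\eta)$, derivatives and products. This gives the bounds on $\Phi'$ and $\Phi''$ in (i). Leibniz's rule gives
\begin{equation}\label{tame}
|\Res'(u)h|_{j,\Lambda}\lesssim\Lambda^2|h|_{j+2,\Lambda},\qquad j\le61d .
\end{equation}
Integrating \eqref{tame} along the segment from $0$ to $R$ yields (ii) whenever $\|\Phi(0)\|_{61d}\lesssim1$. Only (iii) and the size of $\Phi(0)$ will remain to be checked.

\subsection{Moving the residual away from the packet}

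The next lemma is the main estimate of the paper. On $\R\times\T$ we put
\[
\|f\|_\pm=\|\la X\ra^{\pm1}M^{-1}f\| ,
\]
and we take $u_a$ from Lemma \ref{approx} with $m_0\ge d_0+m$.

\begin{lemma}\label{apriori}
Let $\Lambda\ge1/\eps$. Let $u$ be real and even, and let $u-u_a$ satisfy \eqref{H} with the weight $\eps^3\la X\ra^{-2}$. For a real odd $Z\in C_c^\infty(\R\times\T)$ put
\[
U=\partial_\xi Z,\qquad g=\partial_tZ+F'(u)U .
\]
Then $\|\cS U\|_-\lesssim\eps^{-2}\|\la D\ra^2g\|_+$.
\end{lemma}

\noindent\textbf{Proof.} Let $\mathcal N=\|\cS U\|_-$ and $\mathcal D=\eps^{-2}\|\la D\ra^2g\|_+$. We show that $\mathcal N\lesssim\eps\mathcal N+\mathcal D$.

\medskip
\textbf{a)} \emph{High frequencies.} We have $\Res'(u)U=\partial_\xi g$. Apply Lemma \ref{energy} with
\[
\varrho=\eps\la X\ra^{-2},\qquad\varphi=C_1\arctan X,\qquad\mu=C_1\varrho,\qquad Y=M^{-1}e^\varphi\cS U .
\]
For $\eps$ small in terms of $C_1$, the constant in that lemma does not depend on $C_1$. Fix $C_1$ so large that $c\,\partial_\xi\varphi-C\varrho\ge\varrho$. The factors $e^{\pm\varphi}$ are bounded with all derivatives and can be removed by \eqref{conj}. We obtain
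\[
\mathcal N\lesssim\|\la D\ra^{-1/2}\cS U\|_-+\eps^{-1}\|\cS\partial_\xi g\|_+ .
\]
The multiplier $\la D\ra^{-1/2}(1-\chi(D/k_1))$ has norm $\cO(k_1^{-1/2})$. For a large fixed $k_1$ this part can be absorbed, and so
\begin{equation}\label{high}
\mathcal N\lesssim\|\chi(D/k_1)U\|_-+\eps\mathcal N+\mathcal D .
\end{equation}

From now on a \emph{cut-off} is a multiplier $\psi(n,k)$ which does not depend on $\eps$, is bounded with all its $k$-derivatives, and vanishes for large $|k|$. Put
\[
Q_1=2N_2(\sE A,\cdot),\qquad Q_2=2N_2(W_2,\cdot)+3N_3(\sE A,\sE A,\cdot).
\]
By Lemma \ref{kernel} and \eqref{Fprime}, $N'(\tilde u)\in\cB^1(\la X\ra^{-2})$ depends holomorphically on $\tilde u$, as long as $\tilde u$ satisfies \eqref{H} with a small multiple of $\la X\ra^{-2}$. Cauchy's estimates and \eqref{ua} give, for every cut-off,
\begin{equation}\label{expand}
\begin{gathered}
\|\psi N'(u)U\|_+\lesssim\eps\mathcal N,\qquad\|\psi(N'(u)-\eps Q_1)U\|_+\lesssim\eps^2\mathcal N,\\
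\|\psi(N'(u)-\eps Q_1-\eps^2Q_2)U\|_+\lesssim\eps^3\mathcal N .
\end{gathered}
\end{equation}
Also $\|\psi U\|_-\lesssim\mathcal N$. By the definition of $g$, the identity
\begin{equation}\label{UG}
U=\cG\big(g-N'(u)U\big)
\end{equation}
holds in Fourier space outside the poles of $\cG$.

\medskip
\textbf{b)} \emph{Regular frequencies.} If the support of $\psi$ does not meet $\mathcal C$, then $\psi\cG$ is bounded with its derivatives. By \eqref{expand} and \eqref{UG},
\begin{equation}\label{ell}
\|\psi U\|_-\lesssim\eps\mathcal N+\mathcal D .
\end{equation}

\medskip
\textbf{c)} \emph{Radiation points.} Let $\psi$ be supported close to one radiation point, and let $k_*$ be the corresponding pole. If $f(\xi)\to0$ at infinity, then $\|f\|_{L^\infty}\le\|(D-k_*)f\|_{L^1}$, and hence
\[
\|\la X\ra^{-1}f\|_{L^2}\le\frac\pi\eps\,\|\la X\ra(D-k_*)f\|_{L^2}.
\]
The symbol $(k-k_*)\psi\cG$ is regular. With a slightly larger cut-off $\psi_1$ we get
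\[
\|\psi U\|_-\lesssim\eps^{-1}\|\psi_1(g-N'(u)U)\|_+\lesssim\|\psi_1Q_1U\|_++\eps\mathcal N+\mathcal D .
\]
Since $A$ is bounded in $\cA$, the spectrum of $\sE A$ lies in any given neighborhood of $\pm(1,k_0)$, up to an exponentially small error. By Lemma \ref{resonances} there is therefore a cut-off $\psi_2$, supported away from $\mathcal C$, with $\|\psi_1Q_1U\|_+\lesssim\|\psi_2U\|_-+\eps\mathcal N$. Part b) now gives \eqref{ell} for $\psi$.

\medskip
\textbf{d)} \emph{Carrier points.} Define the envelope $A_U$ by
\[
A_U(X)e^{i\theta}=\chi\big((D-k_0)/\delta\big)e^*(D)U^{(1)} .
\]
We measure envelopes by the norm $\|\cdot\|_-$ of their product with $e^{i\theta}$. On bounded sets of frequencies $(n,k)$ the factor $M^{-1}$ is irrelevant. We write $\simeq$ for equality up to $\cO(\eps\mathcal N+\mathcal D)$.

Near the carrier points $U-\sE A_U$ equals $(1-ee^*)U$, and $(1-ee^*)\cG$ is regular there. Together with b), c) and a partition of unity this gives
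\begin{equation}\label{slaved}
\psi U\simeq\psi\,\sE A_U\qquad\text{for every cut-off }\psi .
\end{equation}
By \eqref{UG} and \eqref{expand},
\[
A_U=\eps^{-2}\gamma_\eps\sP\big(g-N'(u)U\big)\simeq-\gamma_\eps\sP\big(\eps^{-1}Q_1U+Q_2U\big).
\]
The term $\sP Q_1U$ involves only the frequencies of $U$ with $n\in\{0,2\}$ and $|k-nk_0|\le2\delta$. Let $\psi_0$ be a cut-off that equals one there and is supported away from $\mathcal C$. Again by \eqref{UG} and \eqref{expand}, $\eps^{-1}\psi_0U\simeq-\psi_0\cG Q_1U$. Inserting this and using \eqref{slaved}, we find
\[
A_U+\gamma_\eps\sP\big(Q_2-Q_1\psi_0\cG Q_1\big)\sE A_U\simeq0 .
\]

The expression to which $\gamma_\eps$ is applied is $T_\eps'(A)A_U$, apart from cut-off factors that equal one near $\eps\lambda_1=\eps\lambda_2=\eps\lambda_3=0$. On the relevant compact set, its symbols differ from their values at the origin by $\eps^2t_0+\eps\sum_i\lambda_it_i$, where the $t_i$ are $C_c^\infty$ functions of $\eps\lambda_1,\eps\lambda_2,\eps\lambda_3$. Each $t_i$ acts as a superposition of translations with rapidly decaying coefficients. The frequency of $A_U$ is the output frequency minus the two frequencies of $A$. The former is absorbed by $\gamma_\eps$, and the latter by $\partial_XA\in L^\infty$.

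We may therefore replace the symbols by their values at the origin, $A$ by $A_0$, and $\gamma_\eps$ by $\gamma_0$, at the cost of $\cO(\eps\mathcal N)$. The result is $\mathcal JA_U\simeq0$ in $\la X\ra L^2$, with $\mathcal J$ from \eqref{linNLS}. Since $U$ is real and even, $A_U(-X)=\overline{A_U(X)}$. On such functions $\mathcal J$ is invertible, so $A_U\simeq0$. The lemma follows from \eqref{slaved} and \eqref{high}. \qed
\medskip

Let $\Theta(y)=\frac12(y+\la y\ra)$, a smooth version of $\max\{y,0\}$, and put $\varphi_0=\Theta(4L-\la X\ra)$.

\begin{corollary}\label{periodic}
Let $d\ge d_0+20$ and $L=\exp\big(c_0/(12d\eps)\big)$, and take $u_a$ with $m_0=100d$. There are an even function $R_p$ and an odd function $H$ on $\R\times\T$ such that $u_p=u_a+R_p$ satisfies
\[
\Res(u_p)=e^{-\varphi_0}H,\qquad\|\la\xi\ra^2R_p\|_{H^d}+\|H\|_{H^d}\lesssim L^{-9d}.
\]
\end{corollary}

\noindent\textbf{Proof.} We apply Lemma \ref{newton} to
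\[
\Phi(R,H)=\Res(u_a+R)-e^{-\varphi_0}H .
\]
The unknown $R$ is even and carries $W=\la\xi\ra^2$. The unknown $H$ and the values of $\Phi$ are odd and carry $W=1$. The bounds on $\Phi(0)$ follow from \eqref{res}, \eqref{ua} and \eqref{tame}. To check (iii), let $R$ be $\Lambda$-admissible and let $f$ be odd. Lemma \ref{apriori} applies to $u=u_a+R$ with $m=60d+4$.

We first solve the linearized equation by duality. The function
\[
\tilde f(\xi,t)=\chi\big(X/(10L)\big)\int_0^\xi f(\xi',t)\,d\xi'
\]
is even, and $\partial_\xi\tilde f=f$ for $|X|\le5L$. For $Z,U,g$ as in Lemma \ref{apriori},
\[
|(\tilde f,\Sigma U)|\lesssim\|\la X\ra M\la D\ra\tilde f\|\;\|\cS U\|_-\lesssim\eps^{-2}\|\la X\ra M\la D\ra\tilde f\|\;\|\la D\ra^2g\|_+ .
\]
By the Hahn--Banach theorem there is an even $\tilde h$ with $(\tilde h,\Sigma g)=(\tilde f,\Sigma U)$ for all odd $Z$, and
\[
\|\la X\ra^{-1}M\la D\ra^{-2}\tilde h\|\lesssim\eps^{-2}\|\la X\ra M\la D\ra\tilde f\| .
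\]
For even $Z$ both scalar products vanish by parity. Since $\Sigma F'(u)$ is symmetric, this means that $\Res'(u)\tilde h=\partial_\xi\tilde f$.

The function $\tilde h$ has tails which need not decay. We cut them off and put
\[
h=\chi\big(X/(20L)\big)\tilde h,\qquad \dot H=e^{\varphi_0}\big(\Res'(u)h-f\big).
\]
Then $\Phi'(R,H)(h,\dot H)=f$. On the supports of $\tilde f$ and $h$ we have $\la X\ra\lesssim L$ and $\la\xi\ra\le L^2$. As $\eps^{-2}\le L$, it follows that
\[
|h|_{m-2,\Lambda}\lesssim L^9\Lambda^3|f|_{m+1,\Lambda}.
\]
For $|X|\ge4L$ we have $\varphi_0\le1$, so there $\dot H$ is controlled by \eqref{tame}. For $|X|\le5L$ we have $\dot H=e^{\varphi_0}\Res'(u)(h-\tilde h)$. The support of $h-\tilde h$ is at $\xi$-distance at least $5L/\eps$ from this set. By Lemma \ref{kernel} and \eqref{Fprime} we gain a factor $e^{-2L/\eps}$, which outweighs $e^{\varphi_0}\le e^{4L+1}$. Thus $|\dot H|_{m-4,\Lambda}\lesssim L^9\Lambda^5|f|_{m+1,\Lambda}$. Since $L\le\Lambda$ and $d\ge20$, this proves (iii). \qed

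\subsection{Closing the error estimates}

\noindent\textbf{Proof of Theorem \ref{main}.} Let $d=d_0+20+s$. Apply Corollary \ref{periodic} with $100d$ in place of $d$. This fixes $c_*=c_0/(1200d)$ and gives $u_p$ and $H$. Put
\[
\varphi=\Theta\big(3L-t-\la X\ra\big)-\frac tL,\qquad \kappa=\Theta'\big(3L-t-\la X\ra\big)\in(0,1).
\]
The function $\Theta'(y)$ is comparable to $\la\min\{y,0\}\ra^{-2}$ and controls all its own derivatives. So $\kappa$ is a weight. For $|t|\le L$ we have $-1\le\varphi\le\varphi_0+1$.

We apply Lemma \ref{newton} on $\R\times(-L,L)$, without parity conditions, to
\[
\Phi(R)=\Res(u_p+R),\qquad W=e^\varphi .
\]
By Corollary \ref{periodic},
\[
\|\Phi(0)\|_{61d}=\|e^{\varphi-\varphi_0}H\|_{H^{61d}(\R\times(-L,L))}\lesssim L^{1/2-900d},
\]
so only (iii) has to be checked.

Let $R$ be $\Lambda$-admissible and let $f$ be given. Extend $e^\varphi R$ and $e^\varphi f$ to $\R^2$, with supports in $|t|\le L+1$, by a standard extension operator. Set $u=\chi(t/(2L))\,u_p+R$. If $|t|\le2L$ and $\la X\ra\le L$, then $\kappa\ge\frac12$. If $\la X\ra\ge L$, then $\eps\la X\ra^{-2}\le L^{-2}$. Hence $u$ satisfies \eqref{H} with $m=60d+4$ and
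\[
\varrho=\eps\kappa+L^{-2}.
\]
The hypotheses of Lemma \ref{energy} hold with $\mu=\varrho$, because every $\xi$-derivative of $\varphi$ carries a factor $\eps\kappa$ and because $\Lambda\eps\ge1$. Moreover
\[
c\,\partial_\xi\varphi-\partial_t\varphi\ge(1-\eps)\kappa+L^{-1},
\]
which dominates $C\varrho$ for small $\eps$. We conclude that
\[
(M\cL M^{-1}Y,Y)\ge\frac1{2L}\|Y\|^2\qquad\text{for }Y\in H^1(\R^2).
\]
So the adjoint of $M\cL M^{-1}$ is bounded below by $1/(2L)$ on $H^1$. By the Hahn--Banach theorem there is $Y\in L^2$ with
\[
M\cL M^{-1}Y=Me^\varphi\cS f,\qquad\|Y\|\le2L\|Me^\varphi\cS f\|\lesssim L\Lambda|f|_{m+1,\Lambda}.
\]
Then $h=\cS^{-1}e^{-\varphi}M^{-1}Y$ solves $\Res'(u)h=f$, and $|h|_{m-1,\Lambda}\lesssim L\Lambda^2|f|_{m+1,\Lambda}$. Since $\Res$ is local in time, the restriction of $h$ to $|t|<L$ satisfies (iii).

Lemma \ref{newton} now yields $R$ with $\|e^\varphi R\|_{H^d}\le L^{-9d}$ such that
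\[
u=u_a+R_p+R
\]
solves $\Res(u)=0$ for $|t|\le L$. By the trace theorem, $R_p$ and $R$ are continuous in time with values in $H^s$, and exponentially small there. Together with \eqref{ua} and $\|\la\eps\,\cdot\ra^{-2}\|_{L^2}\lesssim\eps^{-1/2}$, this gives both error bounds. For $|\xi|\le L$ and $|t|\le L$ we have $\varphi\ge L$, and therefore $|u-u_p|=|R|\le e^{-L}$. Returning to $x=\xi+ct$ completes the proof. \qed

\section{Discussion}

Theorem \ref{main} shows that the balance between dispersion and nonlinearity described by the NLS soliton survives in the full water wave problem beyond all orders in $\eps$. The linear evolution of the same packet starts to decay after a time of order $\eps^{-2}$. The nonlinear solution keeps its height, width and speed up to time $e^{c_*/\eps}$.

We expect that only the value of $c_*$ can be improved. The radiation points of Lemma \ref{resonances} should drain the packet at an exponentially small rate. For Klein--Gordon breathers this mechanism was predicted in \cite{SK87}, and the exponentially small obstruction to exact breathers was established in \cite{GGSZ25}. We have not proved a corresponding lower bound for \eqref{WW}.

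The theorem asserts the existence of a solution, and its initial data contain corrections to $\eps\psi_{NLS}$ of all orders. It makes no claim about general nearby data. The proof uses the linearization only at the frequencies $n\Omega$, together with a rough bound for its growth, and the stability of the packet remains open.

Finite depth and the absence of surface forces enter at identifiable places. In infinite depth the kernel in Lemma \ref{kernel} no longer decays exponentially, so the far field cannot be separated from the packet with the accuracy $e^{-L}$. With surface tension or an ice cover, as in the model problems of \cite{H20}, the group velocity is unbounded and the last step of our proof does not apply. These cases seem to require information on the growth of non-periodic perturbations.

\end{document}
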